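\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{{\bf R}}
\newcommand{\N}{{\bf N}}
\newcommand{\n}{{\bf n}}
\title{The Affine Shape of Every Type II Singularity of the Planar Curve Shortening Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Coiculescu and Schwartz proved that a symmetric figure-eight with convex lobes and monotone curvature takes on the affine shape of a bowtie as it vanishes under the curve shortening flow. We extend their theorem to every Type II singularity of every closed immersed plane curve, with no restriction on the multiplicity. After an explicit diagonal rescaling, each branch of the singularity converges to a generalized bowtie, made of arcs $y=c_ix^n$ and vertical segments. When $n=1$ the slopes $c_i$ are rational, and only finitely many shapes are possible in each multiplicity. Every figure-eight with lobes of equal area has the ordinary bowtie as its limit. We also construct a flow of multiplicity four whose limit is a bowtie with a bar through it.
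\end{abstract}

\section{Introduction}

A smooth closed immersed plane curve $C(0)$ generates a maximal family of curves $C(t)$, $0\le t<T$, whose velocity is the curvature vector. This is the {\it curve shortening flow\/}. We always assume that $C(0)$ is not a multiple cover, which costs nothing. The flow has {\it Type I\/} if its curvature is $O((T-t)^{-1/2})$, and {\it Type II\/} otherwise. Embedded curves shrink to round points \cite{GH,G}. More generally, Type I flows are modeled on the closed self-similar solutions of Abresch and Langer \cite{AL,ALT}. Our subject is the shape of a Type II singularity.

Two symmetric examples are well understood. Angenent and Vel\'azquez \cite{AV} analyzed the collapse of the small loop of a locally convex curve and discovered the factor $\log\log\frac1{T-t}$ which will appear below. Coiculescu and Schwartz \cite{CS}, building on Grayson's paper \cite{G3}, studied figure-eights with dihedral symmetry, convex lobes and monotone curvature. Their Bowtie Theorem says that such a curve, stretched so that its bounding box is a square, converges to the quadrilateral $\Join$.

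Angenent et al.\ \cite{A+} asked which other shapes can occur, and conjectured that symmetric curves with more loops converge to ``squeezed'' bowties bounded by $y=\pm x^n$. Recently Angenent, \v Se\v sum and Sun \cite{ASS} proved Grayson's conjecture that every figure-eight with lobes of equal area shrinks to a point, and they asked for its affine shape. In all these affine shapes just two strands of the curve take part. Any number of strands is allowed in the work of Choi, Seo, Su and Zhao \cite{CSSZ1,CSSZ2}, but that work concerns ancient flows.

We will allow any number of strands, and we make no assumption on the curve. Fix a Type II flow and a point $p$. We will see in \S2 that for $t$ near $T$ the critical points of the squared distance to $p$ along $C(t)$ are nondegenerate, and that each critical value has a limit.

\medskip\noindent
{\bf Definition:\/} A {\it strand\/} at $p$ is an arc between two consecutive local maxima such that the minimum between them, called the {\it center\/}, tends to $p$. An end of a strand is a {\it tip\/} if it tends to $p$, and otherwise it is {\it free\/}. A {\it chain\/} is a maximal sequence $S_1,\dots,S_m$ of consecutive strands joined at tips, and $m$ is its {\it multiplicity\/}. {\it Finger\/} $j$ is the arc from the center of $S_j$ to the center of $S_{j+1}$.
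\medskip

If $C(t)$ shrinks to $p$, then the whole curve is one {\it closed\/} chain, with $m$ fingers and indices taken mod $m$. Otherwise each chain has $m-1$ fingers and two free ends, labeled $0$ and $m$. A chain with $m=1$ has bounded curvature near $p$, so the singularities are exactly the chains with $m\ge2$.

\medskip\noindent
{\bf Definition:\/} Given an integer $n\ge1$ and a nonzero $c\in\R^m$, put
$$\xi_j=(-1)^{j+1}\Big(\frac{n+1}{2|c_{j+1}-c_j|}\Big)^{1/(n+1)}.$$
We set $\xi_j=(-1)^{j+1}\infty$ if $c_{j+1}=c_j$ or if $j$ labels a free end. The {\it generalized bowtie\/} $B(n,c)$ consists of the $m$ arcs $y=c_ix^n$, with $x$ between $\xi_{i-1}$ and $\xi_i$, and the vertical segments which join arcs $j$ and $j+1$ over each finite $\xi_j$. We call $c$ {\it critical\/} if $\max_j|c_{j+1}-c_j|=1$ and there are numbers $g_j$ such that
\begin{equation}\label{crit}
c=\sum_j g_j(e_{j+1}-e_j),\qquad g_j(c_{j+1}-c_j)=|g_j|.
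\end{equation}
Here $j$ runs over the fingers and $e_1,\dots,e_m$ is the standard basis.
\medskip

Sets will converge in the Hausdorff metric of the sphere $\R^2\cup\{\infty\}$. For a bounded limit this is ordinary Hausdorff convergence. Our main result is the following.

\begin{theorem}[Affine Shape]\label{main}
Let $\Sigma(t)$ be any chain of multiplicity $m\ge2$ in any Type II flow. After one fixed rigid motion of the plane, there are $n\ge1$ and $c\ne0$ such that the image of $\Sigma(t)$ under $(x,y)\mapsto(x/X,y/Y)$ converges to $B(n,c)$ as $t\to T$, where
$$X=\begin{cases}2\sqrt{(T-t)\log\log\frac1{T-t}}&\text{if }n=1,\\[2pt](T-t)^{1/(n+1)}&\text{if }n\ge2,\end{cases}\qquad Y=\frac{2\pi(T-t)}{X}.$$
If $n=1$ then $c$ is critical. For each $m$ there are finitely many critical vectors, and they are all rational.
\end{theorem}

The vertical segments are what the rescaling leaves of a familiar soliton.

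\begin{theorem}[Grim Reaper]\label{reaper}
Suppose $\xi_j$ is finite, and let $W=|c_{j+1}-c_j||\xi_j|^nY$. Translate the tip of finger $j$ to the origin, dilate by $\pi/W$, and parametrize by arc length from the tip. The result converges in $C^1_{\rm loc}$ to the Grim Reaper $x=(-1)^{j+1}\log\cos y$.
\end{theorem}

Now we return to the normalization of \cite{CS}, using the axes given by Theorem \ref{main}. For a compact set $S$, let $\widehat S$ be its image under the translation and positive diagonal map which carry its bounding box to $[-1,1]^2$.

\begin{theorem}[Bounding Box]\label{box}
Suppose a Type II flow shrinks to a point. If $B(n,c)$ is bounded, then $\widehat{C(t)}\to\widehat{B(n,c)}$. Otherwise the area of the bounding box divided by $T-t$ tends to $\infty$. Whenever $n\ge2$, the sets $\widehat{C(t)}$ converge to a translate of a finite union of monomial arcs and vertical segments.
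\end{theorem}

Each finger encloses a signed area asymptotic to $\pm\pi(T-t)$. So $B(n,c)$ is unbounded precisely when the fingers fill a vanishing fraction of the box.

The next result removes the hypotheses of symmetry, convexity and monotonicity from \cite{CS} and answers the question in \cite{ASS}. A {\it figure-eight\/} is a curve of rotation number $0$ whose only self-intersection is one transverse double point.

\begin{corollary}[Bowtie]\label{eight}
If $C(0)$ is any figure-eight with lobes of equal area, then $\widehat{C(t)}$ converges to the bowtie with vertices $(-1,-1),(1,1),(1,-1),(-1,1)$. With $\Lambda=\log\log\frac1{T-t}$, the bounding box has width asymptotic to $4\sqrt{(T-t)\Lambda}$ and height asymptotic to $\pi\sqrt{(T-t)/\Lambda}$.
\end{corollary}

Higher multiplicity does occur, and it gives new shapes.

\begin{theorem}[Barred Bowtie]\label{bar}
There is a flow which shrinks to a point with $m=4$, $n=1$ and $c=(1,0,-1,0)$. For this flow, $\widehat{C(t)}$ converges to the union of the bowtie and the segment $[-1,1]\times\{0\}$.
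\end{theorem}

We leave two questions open. We do not determine which pairs $(n,c)$ are realized. Also, for a closed chain with $n=1$ and $B(1,c)$ unbounded, a case which requires $m\ge4$, we obtain the limit in Theorem \ref{main} but not the limit of $\widehat{C(t)}$.

Here is how the proof goes. A strand essentially stops moving at distance $r$ from $p$ once $T-t\ll r^2$, and the tips arrive much later than that. So the affine shape is a frozen record of the parabolic scales, cut off at places dictated by area. A three-cylinder argument gives two cases. In one, each strand has a nontrivial Taylor series at the singularity, and this leads to $n\ge2$. In the other, the strands look like lines whose slopes drift slowly. A tip at distance $R\sqrt{T-t}$ pulls the two adjacent slopes together at a rate of about $e^{-R^2/4}$, so only the nearest tips matter. As a result the vector of slopes follows, asymptotically, the gradient flow of the norm $\max_j|c_{j+1}-c_j|$. The critical vectors are the directions in which this gradient flow can reach zero.

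In \S2 we describe strands and fingers. In \S3 we separate the two cases, which we treat in \S4 and \S5. In \S6 we prove the last three results above.

\section{Strands and Fingers}

\subsection{Background}

Until \S6 the flow has Type II. We put $p$ at the origin and shift time so that $T=0$. We write $z=(x,y)$ for position, $s$ for arc length, $\theta$ for a continuous tangent angle, $k=\theta_s$ for the curvature and $\N=(-\sin\theta,\cos\theta)$. The letter $K$ stands for positive constants which may change from line to line. A function along the flow is {\it caloric\/} if $f_t=f_{ss}$. The functions $x$, $y$, $\theta$ and $|z-q|^2+2t$ are caloric. We use four standard facts.

\medskip\noindent{\bf Length bound:\/} The total curvature $\int|k|\,ds$ does not increase \cite{ALT}. Hence $\theta$ has bounded oscillation on each $C(t)$, and $C(t)$ splits into a bounded number of uniformly Lipschitz graphs. In particular its length in any disk of radius $r$ is at most $Kr$.

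\medskip\noindent{\bf Sturmian Principle:\/} At positive times, a nontrivial solution of a linear parabolic equation on the circle has finitely many zeros. Their number does not increase, and it drops at a multiple zero \cite{ANG2}. This applies to linear functions of $z$, and to $z\cdot z_s$, which solves $f_t=f_{ss}+k^2f$. Likewise the number of self-intersections, counted as pairs of parameters, is finite and does not increase \cite{ANG3}.

\medskip\noindent{\bf Interior estimates:\/} A graph $y=u(x,t)$ moves by $u_t=u_{xx}/(1+u_x^2)$. If $|u_x|\le1$ on $[-2r,2r]\times[t-4r^2,t]$, then $|\partial_x^lu|\le K_lr^{-l}\sup|u|$ on $[-r,r]\times[t-r^2,t]$. This follows from \cite{EH} and linear theory. The same estimate holds for the difference $w$ of two such solutions, because $w_t=(Aw_x)_x$, where $A$ is the mean of $1/(1+v^2)$ as $v$ ranges between the two slopes.

\medskip\noindent{\bf Monotonicity formula:\/} Let $\tau=-\log|t|$ and $D(\tau)=C(t)/\sqrt{|t|}$. On $D(\tau)$, with its own position and curvature, put $\rho=(4\pi)^{-1/2}e^{-|z|^2/4}$ and $\phi=k+\frac12z\cdot\N$. Huisken's formula \cite{H}, weighted by a function of $\theta$ as in Neves \cite{N}, says that in the absence of boundary terms
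\begin{equation}\label{mono}
\frac d{d\tau}\int g(\theta)\rho\,ds=-\int\big(g''(\theta)k^2+g(\theta)\phi^2\big)\rho\,ds.
\end{equation}
We also record the elementary identity
\begin{equation}\label{first}
\big((z\cdot\N)\rho\big)_s=-(z\cdot z_s)\,\phi\rho.
\end{equation}

\subsection{The Freezing Lemma}

The following form of the maximum principle needs no curvature bound.

\begin{lemma}[Freezing]
Let $\Delta$ be the closed disk with center $q$ and radius $r$, and let $8(t_2-t_1)\le r^2$. For $t_1\le t\le t_2$, let $\Gamma(t)$ be either $C(t)$ or a continuously varying arc of $C(t)$ with endpoints outside $\Delta$. If $q\in\Gamma(t_2)$, then $\Gamma(t_1)$ comes within $\sqrt{2(t_2-t_1)}$ of $q$. If also $f$ is caloric, with oscillation at most $K$ on each $\Gamma(t)\cap\Delta$, then at any point of $\Gamma(t_2)$ located at $q$,
$$f\le\sup_{\Gamma(t_1)\cap\Delta}f+4K(t_2-t_1)/r^2.$$
\end{lemma}

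\begin{proof}
The caloric function $\omega=|z-q|^2+2(t-t_1)$ is at least $r^2$ at the endpoints. By the minimum principle, each $\Gamma(t)$ has a point where $\omega\le2(t_2-t_1)\le r^2/4$. This gives the first claim. Subtract a constant from $f$ so that the supremum in the statement is $0$, and let $K^*$ be the maximum of $f$ in $\Delta$ over all the times. The maximum principle gives $f\le K^*\omega/r^2$ in $\Delta$. So each $\Gamma(t)\cap\Delta$ has a point with $f\le K^*/4$. Hence $K^*\le K+K^*/4$, and $K^*\le2K$.
\end{proof}

\subsection{The Strands are Straight}

We cut the curve at the critical points of $|z|^2$, as is done for ancient flows in \cite{CSSZ1}, from which we borrow the words finger and tip. By the Sturmian Principle these points are eventually nondegenerate. The quantity $|z|^2+2t$ decreases along a local maximum and increases along a local minimum. Thus the critical values have limits, the centers satisfy $|z|^2\le2|t|$, and the local maxima satisfy $|z|^2\ge2|t|$. Some fixed disk about the origin eventually meets $C(t)$ only in strands.

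Fix a chain. Let $\theta_i(t)$ be the value of $\theta$ at the center of $S_i$. Let $r_{i-1}(t)$ and $r_i(t)$ be the values of $|z|$ at its two ends; these are decreasing functions. The center divides $S_i$ into two {\it half-strands\/}, on each of which $|z|$ is monotone. Let $P(r)$ be the part of the evolving chain where $|z|\le r$ and $-r^2\le t<0$.

\begin{lemma}\label{lines}
We have $r_j(t)/\sqrt{|t|}\to\infty$. As $r\to0$, the flows $r^{-1}S_i(r^2t)$, rotated by $-\theta_i(-r^2)$, converge smoothly, as single graphs, to the static $x$-axis on compact subsets of $\R^2\times(-\infty,0)$.
\end{lemma}

\begin{proof}
By Equation \ref{mono} with $g=1$, there are times $\tau_\nu\uparrow\infty$ with $\tau_{\nu+1}-\tau_\nu\to0$ along which $\int\phi^2\rho\to0$. Parametrize $D(\tau_\nu)$ by arc length from any points which stay bounded. The curvature is bounded in $L^2_{\rm loc}$, so a subsequence converges in $C^1_{\rm loc}(\R)$ to a curve with $\phi=0$. By Equation \ref{first}, $(z\cdot\N)\rho$ is constant on the limit. So the limit is either a line through the origin or a bounded curve.

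Suppose a bounded limit occurs. By the length bound, the whole of $D(\tau_\nu)$ then converges along the subsequence to a closed self-similar curve. Up to rotation there are finitely many of these with the given rotation number \cite{AL}, and they lie in some disk $|z|<K$. By the same compactness, if $\nu$ is large and $D(\tau_\nu)$ lies in $|z|<2K$, then it is $C^1$-close to one of them and lies in $|z|<K$. Since $\max|z|$ decreases on $C(t)$, the next curve $D(\tau_{\nu+1})$ lies in $|z|<2K$. By induction all late $D(\tau_\nu)$ are $C^1$-close to a compact family of smooth curves. Short-time smoothing \cite{ANG1} now bounds the curvature of $D(\tau)$, contrary to Type II.

So all the limits are lines through the origin. Such a line has no critical point of $|z|^2$ with $|z|^2\ge2$. Hence $r_j/\sqrt{|t|}\to\infty$ along the times $\tau_\nu$, and therefore at all times, because $r_j$ decreases.

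Given $L>1$, choose one of these times $t_1\in[-2Lr^2,-Lr^2]$, and take the line close to $S_i(t_1)$ as the $x$-axis. Apply the Freezing Lemma to $\pm\theta$ and $\pm y/r$ on $S_i$, in disks of radius $Rr$. Let $r\to0$ and then $R\to\infty$. We find that $\theta$ and $y/r$ tend to $0$ for $|z|\le Lr$ and $t_1\le t\le-r^2/L$. The interior estimates finish the proof.
\end{proof}

\begin{lemma}[Straightness]
For each finger there is a sign $\epsilon_j$ such that $\theta_{j+1}-\theta_j\to\epsilon_j\pi$. Given $\eta>0$, the following hold in $P(r)$ once $r$ is small.
\begin{enumerate}
\item Finger $j$ lies within $\eta r$ of the ray from the origin at angle $\theta_j(-r^2)$. At its points with $|z|\ge\eta r$, the angle $\theta$ is within $\eta$ of the interval between $\theta_j(-r^2)$ and $\theta_{j+1}(-r^2)$. A free half of $S_i$ lies within $\eta r$ of the ray at angle $\theta_i(-r^2)$ or $\theta_i(-r^2)+\pi$.
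\item At a point of $S_i(t)$ we have $|\theta-\theta_i(-r^2)|\le\eta$ if $\eta r\le|z|\le r_j(t)-\eta r$, where $j$ labels the end of the half-strand containing the point. The same conclusion holds if $r_{i-1}(t),r_i(t)\ge2r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\eta'\ll\eta^3$. By Lemma \ref{lines}, each half-strand is smoothly close to its own ray for $-r^2\le t\le-\eta'r^2$. For a later point, apply the Freezing Lemma to $\pm\theta$ from time $-\eta'r^2$, in the disk of radius $\eta r/2$ about the point. As the arc we take the half-strand, the whole strand, or the finger, as appropriate. Its endpoints avoid the disk, because $r_j$ decreases and the centers satisfy $|z|^2\le2|t|$. This proves both items, except that so far a finger is only known to lie near the union of two rays.

Choose $t$ with $r_j(t)=r$. The part of finger $j$ with $|z|\ge r/2$ is a connected arc within $o(r)$ of the two rays, and it runs from one to the other. So the rays agree up to $o(1)$, and the polar angle $\varphi$ varies by $o(1)$ along the arc. The arc starts and ends almost radially, first outward and then inward, and $\cos(\theta-\varphi)$ vanishes only at the tip. Hence $\theta$ changes by $\pm\pi+o(1)$ along it. By Item 2, the same is true of $\theta_{j+1}(-r^2)-\theta_j(-r^2)$. The sign is eventually constant by continuity.
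\end{proof}

Thus successive fingers point in opposite directions. For a closed chain, $\theta_{m+1}-\theta_1$ is a fixed multiple of $2\pi$, so it equals $\pi\sum\epsilon_j$, and $m$ is even. A chain with $m=1$ therefore has two free ends. Item 2 and the interior estimates then bound its curvature near the origin. From now on $m\ge2$.

\subsection{The Finger Lemma}

\begin{lemma}[Area]
In any rotated coordinates, the integral of $y\,dx$ over finger $j$ is $-(\epsilon_j\pi+o(1))|t|$. This remains true if the endpoints are moved a distance $o(\sqrt{|t|})$ along the curve.
\end{lemma}

\begin{proof}
Let $\mathcal A=\frac12\int z\wedge z_s\,ds$ over the finger. Then $\mathcal A'=-(\theta_{j+1}-\theta_j)+\frac12[z\wedge\dot z]$, where $\dot z$ is the velocity of a center. The boundary term is $o(1)$ by Lemma \ref{lines}. Also $\mathcal A\to0$, by the length bound. Finally, $\int y\,dx=\frac12[xy]-\mathcal A$, and the centers have $|z|=o(\sqrt{|t|})$.
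\end{proof}

We write $S_i$ as $y=u_i(x,t)$ wherever the lemmas above make it a graph. Let $h_n(x,t)$ be the polynomial solution of $h_t=h_{xx}$ with $h_n(x,0)=x^n$. For $t<0$ it is a rescaled Hermite polynomial, with $n$ simple zeros placed symmetrically about $x=0$.

\begin{lemma}[Finger]
Let $r_\nu\to0$, $H_\nu=o(r_\nu)$, $t_\nu=o(r_\nu^2)$ and $r_j(t_\nu)/r_\nu\to\xi\in(0,\infty]$. Use rotated coordinates, which may depend on $\nu$, such that $\theta_j(-r_\nu^2)\to0$. Suppose that for some $n\ge1$:
\begin{itemize}
\item for each $\lambda>0$ and all large $\nu$, we have $|y|\le K\lambda^nH_\nu$ on the part of finger $j$ in $P(\lambda r_\nu)$;
\item $u_i(r_\nu x,r_\nu^2t)/H_\nu\to c_ih_n(x,t)$ locally uniformly in $\{t<0\}$, for $i=j,j+1$.
\end{itemize}
Then the image of the finger at time $t_\nu$ under $(x/r_\nu,y/H_\nu)$ converges to the union of the two arcs $y=c_ix^n$, $0\le x\le\xi$, and, if $\xi<\infty$, the vertical segment joining their ends. The analogous statement, with $\xi=\infty$, holds for a free half-strand. If $\xi<\infty$ then
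\begin{equation}\label{area}
\frac{\pi|t_\nu|}{r_\nu H_\nu}\to\epsilon_j(c_{j+1}-c_j)\frac{\xi^{n+1}}{n+1}.
\end{equation}
If moreover $c_j\ne c_{j+1}$ and $W_\nu=|c_{j+1}-c_j|\xi^nH_\nu$, then the finger, centered at its tip and dilated by $\pi/W_\nu$, converges in $C^1_{\rm loc}$ to $x=\log\cos y$.
\end{lemma}

\begin{proof}
Points with $|z|/r_\nu\to\infty$ are sent to infinity. Points with $|z|/r_\nu\to0$ are sent to the origin, by the first hypothesis. By Straightness it remains to consider points with $z/r_\nu\to(x_0,0)$, where $0<x_0\le\xi$. Apply the Freezing Lemma to $\pm y/H_\nu$ from time $-\eta^4r_\nu^2$, in a disk of radius $\eta r_\nu$. Let $\nu\to\infty$ and then $\eta\to0$. If $x_0<\xi$ we may use the half-strand as the arc, and we get $y/H_\nu\to c_ix_0^n$. If $x_0=\xi$ we use the finger, and all limits of $y/H_\nu$ lie between $c_j\xi^n$ and $c_{j+1}\xi^n$. By connectedness they fill that interval.

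The parts of the finger within $\eta r_\nu$ of the origin or the tip contribute $O(\eta r_\nu H_\nu)$ to $\int y\,dx$, by the length bound. The rest consists of two graphs. So the Area Lemma gives Equation \ref{area}.

For the last claim we use the caloric function $\theta-\pi y/W_\nu$. Functions of this kind are used to detect translators in \cite{NT,LSS}. By Equation \ref{area}, $c_{j+1}-c_j$ has sign $\epsilon_j$. So at time $-\eta^4r_\nu^2$ our function has nearly the same value on the two strands near $x=\xi r_\nu$. The same application of the Freezing Lemma shows that at time $t_\nu$ it is constant up to $o(1)$ within distance $o(r_\nu)$ of the tip. At the tip $\theta\to\epsilon_j\pi/2$, by Straightness. So the dilated curve satisfies $\theta=\epsilon_j\pi/2+y+o(1)$ on bounded sets. Now integrate $z_s=(\cos\theta,\sin\theta)$.
\end{proof}

\section{The Dichotomy}

Let $M(r)$ be the least number such that $P(r)$ lies within distance $M(r)$ of some line through the origin. We call such a line {\it optimal\/} at scale $r$. The function $M$ is nondecreasing. It is positive by the Sturmian Principle, and $M(r)=o(r)$ by Straightness. For an $m$-tuple $v$ of functions on $\Pi_\lambda=[-\lambda,\lambda]\times[-\lambda^2,0)$, define the seminorm
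$$\|v\|_\lambda=\min_{b\in\R}\max_i\sup_{\Pi_\lambda}|v_i-bx|.$$

\begin{lemma}\label{blow}
Let $r_\nu\to0$ and $H_\nu=o(r_\nu)$. Suppose $|y|\le KH_\nu$ on $P(Lr_\nu)$, in rotated coordinates depending on $\nu$. Along a subsequence, $u_i(r_\nu x,r_\nu^2t)/H_\nu$ converges smoothly in the interior of $\Pi_L$ to a solution $v_i$ of the heat equation, with $|v_i|\le K$. For $0<\lambda<L$,
$$\sup_{P(\lambda r_\nu)}|y|/H_\nu\to\max_i\sup_{\Pi_\lambda}|v_i|,\qquad M(\lambda r_\nu)/H_\nu\to\|v\|_\lambda.$$
\end{lemma}

\begin{proof}
The limits $v_i$ exist by Lemma \ref{lines} and the interior estimates. They are uniformly continuous on each $\Pi_\lambda$. Fix $b$. The supremum of $|y/H_\nu-bx/r_\nu|$ on $P(\lambda r_\nu)$ tends to $\max_i\sup_{\Pi_\lambda}|v_i-bx|$. Indeed, times up to $-\eta^4r_\nu^2$ are controlled by the convergence. Later times are controlled by the Freezing Lemma, applied to the whole chain in disks of radius $\eta r_\nu$. This convergence is locally uniform in $b$. Since optimal lines have slope $O(H_\nu/r_\nu)$, we may minimize over $b$.
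\end{proof}

The next lemma follows the pattern of Simon's three-annulus lemma \cite{S}. Compare also \cite{LSS}.

\begin{lemma}[Three Cylinders]
There is $L>1$ such that, for $d\in\{1/2,3/2\}$ and all small $r$,
$$M(Lr)\le L^dM(r)\quad\Longrightarrow\quad M(r)\le L^dM(r/L).$$
\end{lemma}

\begin{proof}
Suppose this fails for a given $L\ge 4$ along $r_\nu\to0$. Apply Lemma \ref{blow} with $H_\nu=M(r_\nu)$, taking an optimal line at scale $Lr_\nu$ as the $x$-axis. We get $|v_i|\le L^d$, $\|v\|_1=1$ and $\|v\|_{1/L}\le L^{-d}$. Let $l=d-1/2$, and let $U_i(x)$ be the Taylor polynomial of degree $l$ of $v_i(x,0^-)$ at $x=0$. The derivative estimates for the heat equation give $|v_i-U_i|\le KL^d(\lambda/L)^{l+1}$ on $\Pi_\lambda$ for $\lambda\le1$, with an absolute constant $K$. Also $\|U\|_1\le L^l\|U\|_{1/L}$. Hence
$$1\le KL^{d-l-1}+L^l\big(L^{-d}+KL^{d-2l-2}\big)\le(2K+1)L^{-1/2}.$$
This is false for large $L$.
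\end{proof}

\begin{lemma}[Dichotomy]
One of the following holds.

{\bf Monomial case:\/} $M(r)\le Kr^{3/2}$ for small $r$.

{\bf Polygonal case:\/} Take an optimal line at scale $r$ as the $x$-axis. Then
\begin{equation}\label{growth}
|y|\le K\lambda^{3/2}M(r)\quad\text{on }P(\lambda r)
\end{equation}
whenever $\lambda\ge1$ and $\lambda r$ is small. Every sequence $r\to0$ has a subsequence along which $u_i(rx,r^2t)/M(r)\to\gamma_ix$ smoothly on compact subsets of $\{t<0\}$, where $\max\gamma_i=1$ and $\min\gamma_i=-1$. For each $\lambda>0$, both $M(\lambda r)/M(r)$ and $\sup_{P(\lambda r)}|y|/M(r)$ tend to $\lambda$.
\end{lemma}

\begin{proof}
If $M(Lr)\le L^dM(r)$ for one sufficiently small $r$, then iteration and monotonicity give $M(\lambda r)\le K\lambda^dM(r)$ whenever $\lambda\ge1$ and $\lambda r$ is small. For $d=1/2$ this contradicts $M(r)=o(r)$. Hence $M(Lr)>L^{1/2}M(r)$ for all small $r$. If $M(Lr)>L^{3/2}M(r)$ for all small $r$, we are in the monomial case.

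Otherwise $M(\lambda r)\le K\lambda^{3/2}M(r)$. Optimal lines at scales $r$ and $2r$ make an angle of at most $KM(2r)/r$. Summing these angles gives Equation \ref{growth}. Lemma \ref{blow} now gives limits $v_i$ on $\R\times(-\infty,0)$ which are $O(\lambda^{3/2})$ on $\Pi_\lambda$ as $\lambda\to\infty$. By the derivative estimates they are affine functions of $x$ alone. Their constant terms vanish, because $\|v\|_{L\lambda}\ge L^{1/2}\|v\|_\lambda$ forces $\|v\|_\lambda\to0$ as $\lambda\to0$. The remaining claims follow from the two limits in Lemma \ref{blow}.
\end{proof}

\section{The Polygonal Case}

In this chapter we prove Theorems \ref{main} and \ref{reaper} in the polygonal case. We use the time $\tau$, and integrals are taken on $D(\tau)$. Define
$$\mu(\tau)=e^{\tau/2}M(e^{-\tau/2}),\qquad R_j=r_j/\sqrt{|t|},\qquad\vartheta_i=\theta-\pi(\epsilon_1+\dots+\epsilon_{i-1}).$$
Let $a_i$ be the value of $\vartheta_i$ at the center of $S_i$. For a closed chain, $a_{m+1}=a_1$. Let $\bar a$ be the mean of the $a_i$, and put
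$$b_i=a_i-\bar a,\qquad\n_j=\epsilon_j(e_{j+1}-e_j),\qquad\delta_j=\n_j\cdot b,\qquad J(b)=\max_j|b_{j+1}-b_j|.$$
The function $J$ is a norm on vectors with sum zero. We know that $\mu\to0$. By the Dichotomy Lemma, $|b|$ and $J(b)$ are comparable to $\mu$, and both $a$ and $\mu$ change by $o(\mu)$ in unit time. Hence, for each $\eta>0$ and all large $\tau,\tau'$,
\begin{equation}\label{potter}
\mu(\tau')\le2e^{\eta|\tau-\tau'|}\mu(\tau).
\end{equation}
In particular $\log(1/\mu)=o(\tau)$.

\subsection{Locating the Tips}

Apply Equation \ref{area} along subsequences, with $r_\nu=r_j(t_\nu)$ and $H_\nu=M(r_\nu)$. It gives
\begin{equation}\label{delay}
\frac{2\pi}{R_j(\tau)^2}=\delta_j(\tau')+o(\mu(\tau')),\qquad\tau'=\tau-2\log R_j(\tau).
\end{equation}
Our first goal is to remove the delay from this formula.

By Equation \ref{potter} with $\eta=1/4$, we have $R_j^{-2}\le KR_j^{1/2}\mu$. So $R_j\gg\mu^{-1/3}$. Straightness, Equation \ref{growth} and the interior estimates therefore apply at every scale $\lambda\sqrt{|t|}$ with $1\le\lambda\le\mu^{-1/3}$. They show that the strands of $D(\tau)$ are graphs over the optimal line, with
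\begin{equation}\label{graph}
|u_i|+|\partial_xu_i|\le K\mu(1+|x|)^{3/2}\qquad\text{for }|x|\le\mu^{-1/3}.
\end{equation}
Farther out we use the estimate, valid for $R\ge1$,
\begin{equation}\label{tail}
\int_\tau^{\tau+1}\!\!\int_{|z|\ge R}(1+|z|^2+k^2)\rho\le KR^3e^{-R^2/4}.
\end{equation}
To get it, integrate $\frac d{dt}\int\zeta\,ds=-\int(\zeta k^2+\nabla^2\zeta(z_s,z_s))\,ds$ on $C(t)$ for a spatial cutoff $\zeta$. With the length bound, this yields $\int_\tau^{\tau+1}\int_{|z|\le R}k^2\le KR$. Then sum over annuli.

We will apply Equation \ref{mono} to the chain. If there are free ends, we insert a fixed cutoff function on the unscaled plane which is $1$ near the origin and $0$ near those ends. This adds errors $O(\exp(-e^\tau/K))$, whose integral from $\tau$ to $\infty$ is $O(\mu(\tau)^2)$. We omit the cutoff from the notation. Equation \ref{graph} and the length bound give $\int\rho=m+O(\mu^2)$ over the chain. Hence
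\begin{equation}\label{energy}
\int_\tau^\infty\!\!\int\phi^2\rho\le K\mu(\tau)^2.
\end{equation}

We do not yet know that the optimal lines converge. So we call a time interval {\it level\/} if $|a_1|\le1/10$ throughout it, after one fixed rotation. The estimates below hold uniformly for level intervals whose left endpoints tend to $\infty$.

Fix a smooth odd function $g$ with $g(\vartheta)=\vartheta$ for $|\vartheta|\le1$ and $g(\vartheta)=0$ for $|\vartheta|\ge\pi-1$. On a level interval, integrate $g(\vartheta_i)\rho$ over the two fingers or free half-strands which meet at the center of $S_i$. The integrand vanishes near the neighboring centers. By the Dichotomy Lemma, $(\vartheta_i-a_i)/\mu\to0$ on bounded parts of $S_i$. So Equation \ref{graph} and dominated convergence show that the integral is $a_i+o(\mu)$. Equations \ref{mono} and \ref{energy} now give
\begin{equation}\label{change}
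a_i(\tau_2)-a_i(\tau_1)=-\int_{\tau_1}^{\tau_2}\!\!\int g''(\vartheta_i)k^2\rho+o\big(\mu(\tau_1)+\mu(\tau_2)\big).
\end{equation}

\begin{lemma}[Tip]
We have $a(\tau')-a(\tau)=o(\mu(\tau))$, uniformly for $|\tau'-\tau|\le2\log(1/\mu(\tau))$. Moreover, with every quantity evaluated at the same time,
$$2\pi/R_j^2=\delta_j+o(\mu).$$
\end{lemma}

\begin{proof}
On the stated interval $\mu(\tau')\le\mu(\tau)^{1/2}$, by Equation \ref{potter}. Since $a$ changes by $o(\mu)$ in unit time, the interval is level. By Equation \ref{graph}, $g''(\vartheta_i)$ vanishes for $|z|\le\mu^{-1/3}$. So Equation \ref{tail} makes the double integral in Equation \ref{change} equal to $o(\mu(\tau))$. Thus $a(\tau')-a(\tau)=o(\mu(\tau)+\mu(\tau'))$. Since $\mu$ is comparable to $|b|$, this implies $\mu(\tau')\le K\mu(\tau)$ and proves the first claim.

If $R_j(\tau)\le1/\mu(\tau)$, the second claim follows from the first and Equation \ref{delay}. Otherwise put $\tau'=\tau-2\log(1/\mu(\tau))$. The unscaled tip reaches radius $e^{-\tau'/2}$ at a time $\tau''>\tau$, and $R_j(\tau'')>1/\mu(\tau)$. Equation \ref{delay} at time $\tau''$ gives $\delta_j(\tau')=o(\mu(\tau))$. So in this case both $\delta_j(\tau)$ and $R_j(\tau)^{-2}$ are $o(\mu(\tau))$.
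\end{proof}

In particular $\delta_j\ge-o(\mu)$, and $J(b)=\max_j\delta_j$ for large $\tau$.

\subsection{The Flux Lemma}

On a level interval, let $Z_j$ be the part of finger $j$ where $1\le\epsilon_j\vartheta_j\le\pi-1$. Define
$$f_j=\frac1{\pi-2}\int_{Z_j}k^2\rho,\qquad f=\sum_jf_j.$$
Consider a point of finger $j$ on $D(\tau)$ with $1\le|z|\le1/\mu$. Apply Straightness at the scale $|z|\sqrt{|t|}$, together with the first part of the Tip Lemma. We learn three things.
\begin{enumerate}
\item[(a)] $-1<\epsilon_j\vartheta_j<\pi+1$.
\item[(b)] If the point is in $Z_j$, then $|z|=(1+o(1))R_j$.
\item[(c)] The polar angle is $a_1+o(1)$ mod $\pi$. So if the point is in $Z_j$, then $|z|\le2|z\cdot\N|\le4(|k|+|\phi|)$.
\end{enumerate}
For the same reason, $g''(\vartheta_i)=0$ on a free half of $S_i$ for $|z|\le1/\mu$. By Equation \ref{graph}, points with $|z|\le1$ satisfy (a) and are not in $Z_j$.

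\begin{lemma}[Rate]
Let $I$ be a level interval of length at most $1$. At each time in $I$,
$$f\ge\exp\Big(-\frac{\pi+o(1)}{2J(b)}\Big),\qquad\int_If_j\le\exp\Big(-\frac\pi{2|\delta_j|+o(\mu)}\Big),$$
where the term $o(\mu)$ is positive.
\end{lemma}

\begin{proof}
We have $\int_{Z_j}|k|\ge\pi-2$, and finger $j$ has length at most $KR_j$. By Cauchy--Schwarz, $f_j\ge e^{-R_j^2/4}/(KR_j)$. Choose $j$ with $\delta_j=J(b)$ and use the Tip Lemma. For the upper bound, (b) gives $|z|\ge\min((1-o(1))R_j,1/\mu)$ on $Z_j$. Now use Equation \ref{tail} and the Tip Lemma.
\end{proof}

These bounds determine $f_j$ only roughly. What saves us is that the two strands of a finger feel the same flux, whatever its size.

\begin{lemma}[Flux]
Let $[\tau_1,\tau_2]$ be level. Put $F_j=\int_{\tau_1}^{\tau_2}f_j$ and $F=\sum F_j$. Then
$$a(\tau_2)-a(\tau_1)=-\sum_jF_j\n_j+o\big(F+\mu(\tau_1)+\mu(\tau_2)\big).$$
\end{lemma}

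\begin{proof}
Call a term negligible if it can be absorbed in the stated error. By Equation \ref{tail}, the region $|z|\ge1/\mu$ contributes $O(\exp(-\mu^{-2}/5))$ to each integral below in unit time. Cut $[\tau_1,\tau_2]$ into one short initial interval and unit intervals. The contribution is $o(\mu(\tau_1))$ on the first, and $o(\int f)$ on each of the others by the Rate Lemma. So this region is negligible.

Let $\psi$ be a fixed smooth function supported in $[1,\pi-1]$, with integral $1$. We claim that, on finger $j$,
\begin{equation}\label{same}
\int_{\tau_1}^{\tau_2}\!\!\int\psi(\epsilon_j\vartheta_j)k^2\rho=F_j+\text{negligible terms}.
\end{equation}
There is a Lipschitz function $G$, supported in $[1,\pi-1]$, with $G'=\psi-1/(\pi-2)$ on that interval. Replace one factor $k$ by $\phi-\frac12z\cdot\N$, integrate by parts, and use Equation \ref{first}. The result is
$$\int G'(\epsilon_j\vartheta_j)k^2\rho=\int\Big(G'(\epsilon_j\vartheta_j)k-\frac{\epsilon_j}2G(\epsilon_j\vartheta_j)\,z\cdot z_s\Big)\phi\rho.$$
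The integrand on the right is supported in $Z_j$. By (c), it is at most $K(|k\phi|+\phi^2)\rho$ in size where $|z|\le1/\mu$. By Cauchy--Schwarz and Equation \ref{energy}, this part contributes at most $K\mu(\tau_1)\sqrt F+K\mu(\tau_1)^2$ after integration in time. This is negligible, and the claim follows.

On finger $i$ we have $g''(\vartheta_i)=\epsilon_ig''(\epsilon_i\vartheta_i)$. On finger $i-1$ we have $g''(\vartheta_i)=-\epsilon_{i-1}g''(\pi-\epsilon_{i-1}\vartheta_{i-1})$. By (a), only the restriction of $g''$ to $[1,\pi-1]$ matters, and this has integral $-1$. So Equations \ref{change} and \ref{same} say that $a_i$ changes by $\epsilon_iF_i-\epsilon_{i-1}F_{i-1}$, up to negligible terms. A free end contributes nothing. This is the $i$th coordinate of $-\sum F_j\n_j$.
\end{proof}

\subsection{The Limit Flow}

\begin{lemma}\label{finite}
There are finitely many critical vectors, and they are rational.
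\end{lemma}

\begin{proof}
By Equation \ref{crit}, $c$ lies in the span of those vectors $e_{j+1}-e_j$ for which $g_j\ne0$, and its inner product with each of them is the sign of $g_j$. These rational linear conditions determine $c$ from the signs of the $g_j$.
\end{proof}

Let $Q(b)=J(b)/|b|$. The monotonicity of this quotient, used below, is familiar from the theory of homogeneous gradient flows \cite{BB}.

Suppose $\tau_1$ is large and $|a_1(\tau_1)|\le1/20$. Introduce the new time
$$\sigma=\frac1{|b(\tau_1)|}\int_{\tau_1}^\tau f.$$
As long as $\sigma\le1/4$ and $[\tau_1,\tau]$ is level, the Flux Lemma gives $|a(\tau)-a(\tau_1)|\le|b(\tau_1)|/2$. So the interval does stay level. Since $b\to0$, the value $\sigma=1/4$ is reached at a finite time $\tau_2$. We call $[\tau_1,\tau_2]$ a {\it step\/}.

\begin{lemma}[Limit Flow]
Take any sequence of steps with $\tau_1\to\infty$. On these steps $\bar a$ changes by $o(|b(\tau_1)|)$. Along a subsequence, $b/|b(\tau_1)|$ converges uniformly to a Lipschitz function $\beta(\sigma)$ on $[0,1/4]$. Almost everywhere, $|\beta|'=-Q(\beta)$ and $Q(\beta)'\le0$. If $Q(\beta)$ is constant, then $\beta/J(\beta)$ is critical for every $\sigma$.
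\end{lemma}

\begin{proof}
The first claim holds because each $\n_j$ has sum zero. Pass to weak-$*$ limits $w_j(\sigma)$ of the ratios $f_j/f$. By the Flux Lemma we get uniform convergence, with
$$\beta'=-\sum_jw_j\n_j,\qquad w_j\ge0,\qquad\sum_jw_j=1.$$
The Tip Lemma gives $\n_j\cdot\beta\ge0$. By the Rate Lemma, a unit interval of $\tau$ takes up $o(1)$ of $\sigma$. The same lemma gives $\int f_j=o(\int f)$ on unit intervals where $|\delta_j|/J(b)$ is bounded away from $1$. Hence $w_j=0$ almost everywhere on the open set where $\n_j\cdot\beta<J(\beta)$. It follows that $\beta\cdot\beta'=-J(\beta)$, which says that $|\beta|'=-Q(\beta)$.

For almost every $\sigma$ we have $J(\beta)'=\n_j\cdot\beta'$ for all $j$ with $\n_j\cdot\beta=J(\beta)$. Averaging with the weights $w_j$ gives $J(\beta)'=-|\beta'|^2$. Therefore
$$Q(\beta)'=\frac{(\beta\cdot\beta')^2-|\beta|^2|\beta'|^2}{|\beta|^3}\le0.$$
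Equality means that $\beta$ is a positive multiple of $\sum w_j\n_j$. Then $\beta/J(\beta)$ is critical, with $g_j$ proportional to $\epsilon_jw_j$. If this holds for almost every $\sigma$, it holds for every $\sigma$, by continuity and Lemma \ref{finite}.
\end{proof}

\subsection{The End of the Proof}

Start at a late time $\tau_0$, rotate so that $a_1(\tau_0)=0$, and take successive steps. Since $Q$ has a positive lower bound, each step multiplies $|b|$ by at most a fixed factor less than $1$. So the total change of $a$ is $O(|b(\tau_0)|)$, and the steps can be continued forever. They cover $[\tau_0,\infty)$, because $b$ does not vanish at a finite time. Thus this whole ray is level. Summing over the steps from any time $\tau$, we see that $\bar a$ converges and that $\bar a(\tau)-\bar a(\infty)=o(\mu(\tau))$.

Next we show that $Q(b)$ converges. If not, choose $\alpha<\alpha'$ strictly between its lower and upper limits, such that $\alpha$ is not the value of $Q$ at a critical vector. There are arbitrarily late times at which $Q(b)=\alpha$ and after which $Q(b)$ stays at least $\alpha$ until it reaches $\alpha'$. Start steps at these times. The limit satisfies $Q(\beta)\le\alpha$ and $Q(\beta(1/4))<\alpha$. So $Q(b)$ drops below $\alpha$ before reaching $\alpha'$, a contradiction.

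Now every limit flow has constant $Q$. So every limit point of $b/J(b)$ is critical. The set of limit points is connected. By Lemma \ref{finite}, $b/J(b)$ converges to a single critical vector $c$.

It remains to find the size of $b$. In each step $|b|$ drops by $(Q(c)+o(1))\int f$. Hence $J(b)\sim E$, where $E(\tau)=Q(c)^2\int_\tau^\infty f$. By the Rate Lemma,
$$E(\tau)-E(\tau+1)=\exp\Big(-\frac{\pi+o(1)}{2E(\tau)}\Big).$$
So the increments of $e^{\lambda/E}$ over unit intervals tend to $0$ if $0<\lambda<\pi/2$, and to $\infty$ if $\lambda>\pi/2$. Thus $E\sim\pi/(2\log\tau)$. Rotate once more so that $\bar a(\infty)=0$. With the Tip Lemma, we have proved that
\begin{equation}\label{slopes}
a_i=\frac{\pi\,(c_i+o(1))}{2\log\tau},\qquad\frac{4\log\tau}{R_j^2}\to|c_{j+1}-c_j|.
\end{equation}

Take $X$ and $Y$ as in Theorem \ref{main} with $n=1$. Then $r_j/X\to|\xi_j|$ and $Y/X=\pi/(2\log\tau)$. The scale $X$ corresponds to the time $\tau'=-2\log X$, and $\log\tau'\sim\log\tau$. The optimal line at that scale has slope $O(Y/X)$. So the Dichotomy Lemma and Equation \ref{slopes} supply both hypotheses of the Finger Lemma, with $r_\nu=X$ and $H_\nu=Y$. For the pieces which point left we first rotate by $\pi$. This proves Theorems \ref{main} and \ref{reaper} in the polygonal case.

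\section{The Monomial Case}

\subsection{Taylor Series}

We return to the unscaled flow and assume $M(r)\le Kr^{3/2}$. Summing the angles between optimal lines shows that these lines converge. Take the limit as the $x$-axis, with $\theta_1\to0$. Then $|y|\le Kr^{3/2}$ on $P(r)$. The Area Lemma and the length bound give $|t|\le Kr_j(t)^{5/2}$.

For $2/5<\gamma<1/2$, let $\Omega_\gamma=\{|x|\le|t|^\gamma,\ t_0\le t<0\}$, with $t_0$ close to $0$. Put $\ell=|t|^\gamma$. Since $r_j\gg\ell$, Straightness and the interior estimates at scale $\ell$ show that $u_i$ is defined on $\Omega_\gamma$, with
\begin{equation}\label{crude}
|\partial_x^lu_i|\le K_l\,\ell^{3/2-l}.
\end{equation}
The sides of $\Omega_\gamma$ move inward so quickly that they barely influence the interior.

\begin{lemma}[Smoothness]
Every derivative of $u_i$ is bounded on every $\Omega_\gamma$.
\end{lemma}

\begin{proof}
Write $u=u_i$ and $A(v)=1/(1+v^2)$. It suffices to bound $q=\partial_x^lu$. We use induction on $l\ge2$, for all $\gamma$ at once. Differentiating the equation gives
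$$q_t=A(u_x)q_{xx}+B_1q_x+B_2q+B_3,\qquad|B_1|+|B_2|+|B_3|\le K|t|^{-1/2}.$$
To check the bounds, note that for $l=2$ we can take $B_1=3A'(u_x)q$, $B_2=A''(u_x)q^2$ and $B_3=0$. These are $O(1/\ell)$ by Equation \ref{crude}. For $l=3$, the only coefficient not bounded by induction is $3A'(u_x)q$, which is also $O(1/\ell)$. For $l\ge4$ all the coefficients are bounded by induction.

Let $\gamma<\gamma'<1/2$ and $\psi=(x/|t|^{\gamma'})^{2\lambda}$, where $\lambda$ is a large integer. By Equation \ref{crude}, $|q|\le K\psi$ on the sides of $\Omega_\gamma$. Since $\psi_t=2\lambda\gamma'\psi/|t|$, the expression $\psi_t-A\psi_{xx}-B_1\psi_x$ is nonnegative where $|x|/\sqrt{|t|}$ exceeds a large constant. Elsewhere it is bounded, provided $\lambda(1-2\gamma')\ge1$. So $K_1e^{-K_2\sqrt{|t|}}(1+\psi)$ is an upper barrier for $\pm q$ on $\Omega_\gamma$, if first $K_2$ and then $K_1$ is large. On $\Omega_{\gamma'}$ this barrier is at most $2K_1$.
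\end{proof}

The domains $\Omega_\gamma$ are convex. So each $u_i$ extends smoothly to the origin, and Taylor's theorem holds there. We give $x$ weight $1$ and $t$ weight $2$, and we measure orders of vanishing by weight. Put $w_j=u_{j+1}-u_j$.

In the next lemma a bound on the number of zeros takes the place of boundary conditions. This is also the theme of \cite[Theorem 3.1]{ASS}, though the statement and proof here are different.

\begin{lemma}[Finite Order]
None of the functions $u_i$, $w_j$ vanishes to infinite order at the origin.
\end{lemma}

\begin{proof}
Let $w$ be one of them. By the Sturmian Principle, $w(\cdot,t)$ has a bounded number of zeros. For $|\zeta|\le1$, put $W(\zeta,\tau)=w(\zeta\sqrt{|t|},t)$. Then $W_\tau=(AW_\zeta)_\zeta-\zeta W_\zeta/2$, with a coefficient $A$ which tends smoothly to $1$.

Suppose $w$ vanishes to infinite order. Then for each integer $\nu\ge1$ the function $e^{\nu^2\tau}(1-\zeta^2)^\nu|W|$ has a positive maximum, at some point $(\zeta_\nu,\tau_\nu)$. Comparison with its value at any fixed late point where it is positive shows that $\tau_\nu\to\infty$. Put
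$$p_\nu=\frac{2\nu\zeta_\nu}{1-\zeta_\nu^2},\qquad\omega_\nu=\sqrt{\nu^2+p_\nu^2},\qquad V_\nu(x,t)=\frac{W(\zeta_\nu+x/\omega_\nu,\ \tau_\nu+t/\omega_\nu^2)}{W(\zeta_\nu,\tau_\nu)}.$$
Since $\omega_\nu(1-\zeta_\nu^2)\ge\nu$, the domains of the $V_\nu$ exhaust $\R^2$. Pass to a subsequence with $p_\nu/\omega_\nu\to\lambda$. Expanding the logarithm of the weight, we get $|V_\nu|\le\exp(\lambda x-(1-\lambda^2)t+o(1))$ on compact sets. So a subsequence converges to a solution $V$ of the heat equation.

The function $U=Ve^{-\lambda x+(1-\lambda^2)t}$ satisfies $|U|\le1$, $U(0,0)=1$ and $U_t=U_{xx}+2\lambda U_x+U$ on $\R^2$. Its Fourier transform is therefore supported at the two points $\pm(1,2\lambda)$. Being bounded and maximal at the origin, $U$ must equal $\cos(x+2\lambda t)$. So the number of zeros of $V_\nu(\cdot,0)$ is unbounded, a contradiction.
\end{proof}

The part of lowest weight in $u_i$ or $w_j$ solves the heat equation. So $u_i$ begins with a nonzero multiple of some $h_{n_i}$, and $w_j$ begins with some $d_jh_{N_j}$, where $d_j\ne0$. The bound $|y|\le Kr^{3/2}$ gives $n_i,N_j\ge2$.

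\subsection{Out to the Tips}

\begin{lemma}[Barrier]
Let $N\ge2$. Let $U(x,t)$ be a polynomial such that $u_j-U$ and $u_{j+1}-U$ vanish to order at least $N$. Then $|y-U|\le Kr^N$ on the part of finger $j$ in $P(r)$, for small $r$. The analogous statement holds for a free half-strand.
\end{lemma}

\begin{proof}
We may assume that the finger points right. Let $\psi=x^N+\lambda x^{N-2}t$ with $\lambda\ge1$, on the region $\sqrt{2\lambda|t|}\le x\le1$. There
$$\psi\ge x^N/2,\qquad\psi_t=\lambda x^{N-2},\qquad|\psi_x|\le Nx^{N-1},\qquad\psi_{xx}\le N^2x^{N-2}.$$
Because $u_j$ solves the equation, $|U_t-A(U_x)U_{xx}|\le K_0x^{N-2}$ and $|U_{xx}|\le K_0$ on this region, with $K_0$ independent of $\lambda$. Here $A(v)=1/(1+v^2)$ again, so $0<A\le1$ and $|A'|\le1$. Hence $V=U+K\psi$ satisfies
$$V_t-A(V_x)V_{xx}\ge\big(K(\lambda-N^2-NK_0)-K_0\big)x^{N-2}.$$
Fix $\lambda$ so that this is positive for all $K\ge1$. In the same way $U-K\psi$ is a strict subsolution.

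For large $K$, the finger lies strictly between these two graphs along $x=\sqrt{2\lambda|t|}$, by Taylor's theorem. It also does so throughout the region at one fixed late time. For a free half-strand we work inside a small fixed disk, and we enlarge $K$ to handle its boundary. At a first contact the curve would be tangent to a barrier, hence locally a graph, and the maximum principle rules this out. This proves the bound for $x\ge\sqrt{2\lambda|t|}$. The rest of the finger has $|z|\le K\sqrt{|t|}$, and Taylor's theorem covers it.
\end{proof}

\begin{lemma}\label{power}
With $N=N_j$, we have $|d_j|\,r_j(t)^{N+1}\sim(N+1)\pi|t|$.
\end{lemma}

\begin{proof}
Assume again that the finger points right, and put $r=r_j(t)$. Let $U$ be the part of the Taylor series of $u_j$ of weight less than $N$. Move the endpoints of the finger to $x=0$, so that $\int y\,dx=\int(y-U)\,dx$. By the Barrier Lemma and the length bound, the parts with $x\le\eta r$ or $x\ge(1-\eta)r$ contribute $O(\eta r^{N+1})$.

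Over $\eta r/2\le x\le(1-\eta/2)r$, both half-strands are graphs of small slope at all times in $[-r^2,t]$, and $|w_j|\le Kr^N$. So $|\partial_tw_j|\le K_\eta r^{N-2}$ for $\eta r\le x\le(1-\eta)r$ at times in $[-r^2/2,t]$. Compare time $t$ with time $-\eta'r^2$, where Taylor's theorem applies. Letting $r\to0$ and then $\eta'\to0$, we get $w_j(x,t)=d_jx^N+o(r^N)$ on this range. Hence $|\int y\,dx|\sim|d_j|r^{N+1}/(N+1)$. Now use the Area Lemma.
\end{proof}

Let $n=\min n_i$, and let $2\pi c_ih_n$ be the part of $u_i$ of weight $n$. Then $c\ne0$. We have $X=|t|^{1/(n+1)}$ and $Y=2\pi X^n$. Taylor's theorem and the Barrier Lemma, with $U=0$, supply both hypotheses of the Finger Lemma for $r_\nu=X$ and $H_\nu=Y$.

If $c_{j+1}\ne c_j$, then $N_j=n$ and $d_j=2\pi(c_{j+1}-c_j)$. Otherwise $N_j>n$. Either way, Lemma \ref{power} gives $r_j/X\to|\xi_j|$. The Finger Lemma now completes the proofs of Theorems \ref{main} and \ref{reaper}.

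\section{The Bowtie Theorems}

\subsection{The Bounding Box}

We prove Theorem \ref{box}. If $B(n,c)$ is bounded, it has positive width and height, so the claim follows from Theorem \ref{main}. If it is unbounded, then some $|\xi_j|$ is infinite. The width of $C(t)$ divided by $X$ then tends to $\infty$. The height divided by $Y$ stays away from $0$, since $c\ne0$. As $XY=2\pi|t|$, this gives the claim about area.

Suppose $n\ge2$. Apply the Barrier and Finger Lemmas to each finger at its own scale, with $r=r_j(t)$ and $H_j=r^{\min(n_j,n_{j+1})}$. The limit consists of two monomial arcs and a vertical segment, possibly a point. It has positive width and height. By Lemma \ref{power}, each $r_j$ and each $H_j$ is asymptotic to a constant times a power of $|t|$. So the ratios $r_j/\max_lr_l$ and $H_j/\max_lH_l$ all converge. Hence the image of $C(t)$ under $(x/\max r_l,\ y/\max H_l)$ converges to a set of the required kind, with positive width and height. This finishes the proof.

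\subsection{Figure-Eights}

We prove Corollary \ref{eight}. The curve remains a figure-eight with lobes of equal area \cite{G3}. The flow has Type II, because closed self-similar curves have nonzero rotation number. So there is a chain with $m\ge2$.

In the monomial case $w_1$ would change sign at least $N_1\ge2$ times, giving too many crossings. So $n=1$. By the Dichotomy Lemma and Equation \ref{slopes}, any two strands with $c_i\ne c_l$ cross within $o(\sqrt{|t|})$ of the origin. A nonconstant vector with $m\ge3$ would give at least two such pairs. Hence $m=2$ and $c=\pm(1/2,-1/2)$.

The chain is closed by \cite[Corollary 1.7]{ASS}, which says that the curve shrinks to a point. Here is a direct argument as well. Suppose the chain has free ends. Any other chain at the origin has multiplicity one, since there is no crossing to spare. Such a strand is smooth up to time $0$. So it is either transverse to the $x$-axis or within $O(|t|)$ of it for $|x|\le\sqrt{|t|}$. In both cases it crosses $S_1$, by Equation \ref{slopes}. So there is no other chain at the origin.

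Apply the Finger Lemma to the two free half-strands, with $H_\nu=M(r_\nu)$ and $t_\nu=o(r_\nu H_\nu)$. They cut $[-r_\nu,-r_\nu/2]\times[-r_\nu,r_\nu]$ into three pieces, each of area at least $r_\nu H_\nu/K$. One of these pieces lies inside a lobe. But the lobe formed by the finger has area $O(|t_\nu|)$ by the Area Lemma, and the two lobes have equal area. This is a contradiction.

So $B(1,c)$ is the bowtie with vertices $(\pm1,\pm1/2)$. The bounding box has width asymptotic to $2X$ and height asymptotic to $Y$, as claimed.

\subsection{The Barred Bowtie}

We prove Theorem \ref{bar} by a one-parameter shooting argument, in the manner of \cite{A+}. Identify $\R^2$ with ${\bf C}$. For $|\alpha|\le\pi/4$, consider the curves
$$z(\omega)=\int_0^\omega ve^{i\theta},\qquad\theta(\omega)=-\pi+(\pi+\alpha)\cos\omega.$$
Here $v$ is smooth, positive, even and $\pi$-periodic, with $\int_0^{\pi/2}v\cos\theta=0$. These are closed curves of period $2\pi$ and rotation number $0$. They are not multiple covers, since $\theta$ has just one maximum. They satisfy
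$$z(-\omega)=-z(\omega),\qquad z(\pi-\omega)=-\overline{z(\omega)},\qquad k<0\text{ on }(0,\pi).$$
The flow preserves these properties, by uniqueness and the maximum principle. So $z=0$ at $\omega=0,\pi$ for all time. At $\omega=\pi/2$ we have $\theta=-\pi$ and $z=i\beta(t)$, where $\beta$ is strictly increasing. The angle $\alpha(t)$ at $\omega=0$ is the maximum of $\theta$, so it does not increase.

For each $\alpha$ the admissible $v$ form a nonempty convex set, and $v$ can be chosen continuously in $\alpha$. When $\alpha=\pi/4$ we can make $\beta>0$ by concentrating $v$ near $0$ and $\pi/2$. So there is a path of initial curves from one with $\alpha<0$ to one with $\beta>0$.

The conditions ``$\alpha(t)<0$ at some time'' and ``$\beta(t)>0$ at some time'' are open along this path. They exclude each other, because both inequalities persist and $\alpha<0$ forces $\beta<0$. Hence some flow satisfies neither condition. For this flow, $0\le\alpha\le\pi/4$ and $\beta<0$ at all times.

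The quarter arc $0\le\omega\le\pi/2$ consists of a concave graph starting at the origin, followed by a convex graph returning to $i\beta$. Since $\beta<0$, this arc is embedded, and its interior lies in $x>0$. By symmetry $z$ is injective on $[0,\pi)$ and on $[\pi,2\pi)$.

The flow has Type II, so it has a chain with $m\ge2$. In either case of the dichotomy, two consecutive strands of the chain cross, forming a loop which shrinks to the singular point. This loop must contain $\omega=0$ or $\omega=\pi$. So the singular point is the origin. By symmetry, $\omega=0$ and $\omega=\pi$ are both centers of strands whose ends are tips.

Along the finger which starts at $\omega=0$, the angle falls from $\alpha$ to $\alpha-\pi+o(1)$. So this finger contains the rightmost point of the quarter arc. Whatever remains of the quarter arc is a graph of bounded slope. Thus the whole curve shrinks to the origin.

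The limiting line of the strands is symmetric about the $y$-axis and has angle $\lim\alpha\in[0,\pi/4]$. So $\alpha\to0$. Between $\omega=0$ and $\omega=\pi$ the angle decreases monotonically by $2\pi+2\alpha$, so there are exactly two fingers there. Hence $m=4$. By symmetry the other two centers are at $\omega=\pm\pi/2$.

In the monomial case $w_1$ would change sign at a positive $x$, and the quarter arc would cross itself. So $n=1$. Finally $a=(\alpha,0,-\alpha,0)$, which gives $c=(1,0,-1,0)$. The set $B(1,c)$ is the bowtie together with the segment $[-1,1]\times\{0\}$, and Theorem \ref{box} completes the proof.

\end{document}
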